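\documentclass[a4paper,oneside,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[comma,round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\be}{\mathbf{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The phase transition of the McCoy--Wu model\\ is of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The planar Ising model is considered with vertical couplings that vary randomly from row to row. McCoy and Wu predicted in 1968 that its free energy is infinitely differentiable but not analytic at the critical point. Infinite differentiability is proved for every nondegenerate law of positive couplings with finite mean. If the law has a density and a finite negative moment, the exact growth of the derivatives at the critical point is determined, and the Taylor series is shown to diverge. At all other temperatures the derivatives grow more slowly. The disorder is fixed and need not be weak.
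\end{abstract}

\section{Introduction}

The specific heat of the planar Ising model diverges at the critical temperature, as \citet{onsager44} showed. To study the effect of impurities, \citet{mccoy68} let the vertical couplings be random from row to row. From an approximate computation for a special narrow distribution they concluded that the divergence is replaced by an infinitely differentiable essential singularity. Their model became a basic example of a transition governed by disorder, see \citet{shankar87} and \citet{fisher95}. \citet{comets19} identified the approximation as a weak disorder limit, and proved the predicted behavior for the explicit integral to which it leads. To our knowledge the prediction has remained open for the lattice model itself.

We prove it here. Parts of the argument parallel the way \citet{szucs14} treats subcritical multitype Galton--Watson processes whose mean matrix may be reducible. Following \citet{mode71}, that paper splits the population into the descendants of the initial members, which die out, and the families of the successive immigrants. It also uses a power of the population size as a Lyapunov function. We observe that the temperature derivatives of the Ising transfer recursion form a reducible subcritical system with immigration, the type being the order of the derivative. A similar splitting into families gives our first theorem, on smoothness. A finer study of their extinction gives the second theorem, on the singularity. The Lyapunov function gives the third, on noncritical temperatures.

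\section{Main results}

Let $H>0$, and let $J,J_1,J_2,\dots$ be independent and identically distributed positive variables with $EJ<\infty$. The partition function of the McCoy--Wu model at inverse temperature $\beta>0$ is
\[
Z_{M,N}=\sum_{\omega}\exp\bigg(\beta\sum_{n=1}^{N}\sum_{i=1}^M H\omega_{i,n}\omega_{i+1,n}
+\beta\sum_{n=1}^{N-1}\sum_{i=1}^M J_n\omega_{i,n}\omega_{i,n+1}\bigg),
\]
where $\omega_{i,n}=\pm1$ and $\omega_{M+1,n}=\omega_{1,n}$. The quenched free energy is
\[
F(\beta)=\lim_{M,N\to\infty}\frac{1}{MN}E\log Z_{M,N}.
\]
It is standard that the limit exists and does not depend on how $M$ and $N$ tend to infinity. The specific heat is $\beta^2F''(\beta)$.

For $\theta\in(0,\pi]$ put
\[
A=\cosh2\beta H-\sinh2\beta H\cos\theta,\qquad D=\cosh2\beta H+\sinh2\beta H\cos\theta,
\]
let $S=\sinh 2\beta H\sin\theta$ and $\varepsilon=S^2/(1+S^2)$, and consider the Markov chain
\begin{equation}\label{eq:X}
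X_0=0,\qquad X_n=\frac DA\tanh^2(\beta J_n)\,\frac{1+X_{n-1}}{1+\varepsilon X_{n-1}},\qquad n=1,2,\dots
\end{equation}
For $\varepsilon=0$ this is the recursion for the conditional mean of a branching process in random environment with one immigrant per generation. The exact part of the work of \citet{mccoy68}, recalled in Section \ref{sec:proofs}, can be written as
\begin{equation}\label{eq:F}
F(\beta)=E\log(2\cosh\beta J)+\log\cosh\beta H+\frac1{2\pi}\int_0^\pi\Lambda(\beta,\theta)\,d\theta,
\end{equation}
where $\Lambda(\beta,\theta)=\lim_{n\to\infty}E\log(1+\varepsilon X_n)$.

Any amount of disorder removes Onsager's divergence.

\begin{theorem}\label{thm:smooth}
If $J$ is not almost surely constant, then $F$ is infinitely differentiable on $(0,\infty)$.
\end{theorem}

For the remaining results we assume that
\begin{equation}\label{eq:ass}
J\text{ has a density, and }EJ^{-\delta}<\infty\text{ for some }\delta>0.
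\end{equation}
No regularity of the density is required. Let $\xi(\beta)=4\beta H+2\log\tanh\beta J$, which is the logarithm of the multiplier in \eqref{eq:X} at $\theta=0$. Its mean increases strictly from $-\infty$ to $\infty$, and the critical point $\beta_c$ of McCoy and Wu is defined by $E\xi(\beta_c)=0$. Put
\[
\mu=E\xi'(\beta_c)=4H+4E\frac{J}{\sinh2\beta_cJ},\qquad
\sigma^2=\operatorname{Var}\xi(\beta_c),\qquad \varrho=\frac{2\mu}{\sigma^2}.
\]

\begin{theorem}\label{thm:critical}
Under \eqref{eq:ass} there are constants $C_*>0$ and $\vartheta\in\R$ such that
\[
F^{(k)}(\beta_c)=k!\,(k-1)!\,\Big(\frac\varrho\pi\Big)^k\Big(C_*\cos\Big(\frac{k\pi}2+\vartheta\Big)+o(1)\Big),\qquad k\to\infty.
\]
\end{theorem}

Growth of this form was found by \citet{comets19} for the integral arising in the weak disorder limit. For fixed disorder, earlier work concerns the behavior of $\Lambda$ as $\varepsilon\to0$ with a given law of the multiplier. \citet{derrida83} predicted a power law in the subcritical case by matching two one-sided problems, and \citet{genovese17} proved it. In the critical case \citet{giacomin22} showed that $\Lambda$ is close to a constant multiple of $1/(|\log\varepsilon|+\text{const})$, and \citet{collin25} weakened their assumptions. These results do not control temperature derivatives. We borrow the matching idea, and carry it out at complex temperatures.

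The growth in Theorem \ref{thm:critical} occurs at no other point.

\begin{theorem}\label{thm:off}
Under \eqref{eq:ass}, for every $\beta\ne\beta_c$ we have $\big(|F^{(k)}(\beta)|/k!^2\big)^{1/k}\to0$ as $k\to\infty$.
\end{theorem}

Of any two consecutive values of the cosine in Theorem \ref{thm:critical}, one has modulus at least $1/\sqrt2$. Hence the three theorems give the prediction of McCoy and Wu in the following form.

\begin{corollary}
Under \eqref{eq:ass} the free energy is infinitely differentiable, and its Taylor series at $\beta_c$ has radius of convergence zero. The quantity $\limsup_k(|F^{(k)}(\beta)|/k!^2)^{1/k}$ equals $\varrho/\pi$ at $\beta_c$ and vanishes elsewhere.
\end{corollary}

Two questions are not settled here. For laws violating \eqref{eq:ass}, such as discrete laws, we prove smoothness only. Also, Theorem \ref{thm:off} does not exclude weaker singularities of Griffiths type away from $\beta_c$.

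\section{Proofs}\label{sec:proofs}

We use logarithmic coordinates. Let $\Gamma=-\log\varepsilon$, $b=\log(D/A)$ and $z_n=b+2\log\tanh\beta J_n$. Define
\[
u(x)=\log(1+e^{-x}),\qquad v(x)=\log(1+e^{x-\Gamma}),\qquad g(x)=x+u(x)-v(x).
\]
With $x_n=\log X_n$, recursion \eqref{eq:X} becomes
\[
y_0=0,\qquad x_n=y_{n-1}+z_n,\qquad y_n=g(x_n),
\]
and $\Lambda=\lim Ev(x_n)$. For $\theta<\pi$ the function $g$ maps $\R$ increasingly onto $(0,\Gamma)$, and
\begin{equation}\label{eq:g}
g(\Gamma-x)=\Gamma-g(x),\qquad g'(x)=(1-\varepsilon)e^{-u(x)-v(x)}\le e^{-|g(x)-x|}.
\end{equation}
For $\Re\beta>0$ we have
\begin{equation}\label{eq:tanh}
|\partial_\beta\log\tanh\beta J|=|2J/\sinh2\beta J|\le1/\Re\beta.
\end{equation}
By Cauchy's estimates and the formulas for $b$ and $\Gamma$, each $\beta$-derivative of positive order of $z_n$ and of $\Gamma$ is bounded, uniformly in $J_n$ and $\theta$, when $\beta$ stays in a compact subset of $(0,\infty)$. The letter $C$ denotes constants that may change from line to line.

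The products $\Pi_{j,n}=g'(x_{j+1})\cdots g'(x_n)$ play the part of the mean size at time $n$ of a family founded at time $j$. We first show that such a family lives for a time of order at most $(1+\Gamma)^2$.

\begin{proposition}\label{prop:extinction}
Let $J$ be nondegenerate, $\theta\in(0,\pi)$, and let $\beta$ lie in a compact subset of $(0,\infty)$. There is an integer $1\le m\le C(1+\Gamma)^2$, with $C$ independent of $\beta$ and $\theta$, such that
\[
E\sup_{y_0\in[0,\Gamma]}\Pi_{j,n}^q\le(3/4)^{\lfloor(n-j)/m\rfloor},\qquad q\ge1,\quad 0\le j\le n.
\]
Moreover, the limit defining $\Lambda$ exists, and $0\le\Lambda\le\log(1+e^{4\beta H})$.
\end{proposition}

\begin{proof}
We have $\sum_{i=j+1}^n(g(x_i)-x_i)=y_n-y_j-\sum_{i=j+1}^nz_i$ and $|y_n-y_j|\le\Gamma$. Thus, by \eqref{eq:g},
\begin{equation}\label{eq:block}
\Pi_{j,n}\le\min\big\{1,\exp(\Gamma-|z_{j+1}+\cdots+z_n|)\big\}
\end{equation}
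for every initial value. Let $Q(Y,\lambda)=\sup_xP(x\le Y\le x+\lambda)$. The Kolmogorov--Rogozin inequality \citep{rogozin61} states that
\[
Q(z_1+\cdots+z_m,\lambda')\le\frac{C\lambda'}{\lambda\sqrt{m(1-Q(z_1,\lambda))}},\qquad \lambda'\ge\lambda>0.
\]
As $J$ is nondegenerate, $Q(z_1,\lambda)$ is bounded away from $1$ for some small $\lambda$, uniformly in $\beta$ and $\theta$. Hence $P(|z_1+\cdots+z_m|\ge\Gamma+1)\ge1/2$ for some $m\le C(1+\Gamma)^2$. Apply \eqref{eq:block} to disjoint blocks of length $m$. The bounds are independent, and their $q$-th moments are at most $(1+e^{-1})/2<3/4$. This proves the inequality.

Since $\partial y_n/\partial y_0=\Pi_{0,n}$ and $0\le v'\le1$, the Markov property at time $j$ gives $|Ev(x_{n+1+j})-Ev(x_{n+1})|\le\Gamma(3/4)^{\lfloor n/m\rfloor}$. So the limit exists. The last bound follows from $\varepsilon X_n\le D/A\le e^{4\beta H}$.
\end{proof}

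For complex $x$ with $|\Im x|\le1$ the formula $g(x)=\log(1+e^x)-\log(1+\varepsilon e^x)$ gives
\begin{equation}\label{eq:strip}
0\le\Re g(x)\le\Gamma,\qquad|\Im g(x)|\le|\arg(1+e^x)|<1.
\end{equation}
The next statement is a variant of the analyticity theorem of \citet{ruelle79}.

\begin{proposition}\label{prop:analytic}
If $J$ is nondegenerate, then $\Lambda$ extends holomorphically to a neighborhood of every point $(\beta_0,\theta_0)\in(0,\infty)\times(0,\pi]$.
\end{proposition}

\begin{proof}
Let $\Sigma=\{\Re x\le x^*,\ |\Im x|\le1\}$. At $(\beta_0,\theta_0)$ we have $b+\sup_\Sigma\Re g<x^*$ if $x^*$ is large. For $\theta_0<\pi$ this follows from \eqref{eq:strip}, and for $\theta_0=\pi$ from $b<0$ and $\Re g\le\log(1+e^{x^*})$. Also, $\sup_\Sigma|\Im g|<1$. So the maps $x\mapsto z_n+g(x)$ send $\Sigma\cup\{-\infty\}$ into $\Sigma$, at a fixed positive distance from its boundary. By \eqref{eq:tanh} and the boundedness of $e^x$ on $\Sigma$, they still map into $\Sigma$ for $(\beta,\theta)$ in a nonrandom complex neighborhood of $(\beta_0,\theta_0)$. If this neighborhood is small, the functions $E\log(1+\varepsilon X_n)$ are holomorphic and uniformly bounded on it. They converge at its real points with $\theta<\pi$, and Vitali's theorem applies.
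\end{proof}

We now recall the derivation of \eqref{eq:F}. Let $M$ be even. In the fermionic representation of \citet{schultz64}, the free boundary vector is $2^{M/2}$ times the vacuum, and the transfer matrices factorize over the pairs of modes $\pm\theta$, where $\theta=\pi/M,3\pi/M,\dots,(M-1)\pi/M$. On the span of the empty and the doubly occupied state of a pair, the horizontal and the normalized vertical transfer matrices act as
\[
\bB=\begin{pmatrix}A&S\\S&D\end{pmatrix},\qquad \bT_n=\begin{pmatrix}1&0\\0&\tanh^2\beta J_n\end{pmatrix}.
\]
This gives the classical identity
\[
Z_{M,N}=2^M\prod_{n=1}^{N-1}(2\cosh\beta J_n)^M\prod_\theta\be_1^\top\bB\bT_{N-1}\bB\cdots\bT_1\bB\be_1,\qquad \be_1=(1,0)^\top.
\]
Since $AD=1+S^2$, the matrix $\bT_n\bB$ maps $(1,SX_{n-1}/D)^\top$ to $A(1+\varepsilon X_{n-1})(1,SX_n/D)^\top$. The factor indexed by $\theta$ is therefore $A^N\prod_{n<N}(1+\varepsilon X_n)$. Let $N\to\infty$ and then $M\to\infty$. The Riemann sums converge because $\Lambda$ is bounded and continuous, and $\int_0^\pi\log A\,d\theta=2\pi\log\cosh\beta H$. This yields \eqref{eq:F}. Its first two terms are real analytic, since $\log(2\cosh\beta J)-\beta J$ is holomorphic and bounded uniformly in $J$ near every $\beta>0$.

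\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Restrict $\beta$ to a compact interval, let $\theta<\pi$, and write $y_n^{(k)}=\partial_\beta^ky_n$. All partial derivatives of positive order of $g$ and $v$ in $(x,\Gamma)$ are bounded. By the chain rule,
\[
y_n^{(k)}=g'(x_n)\,y_{n-1}^{(k)}+W_n^{(k)},\qquad k\ge1,
\]
where the immigration $W_n^{(k)}$ is a finite linear combination, with uniformly bounded coefficients, of products $y_{n-1}^{(i_1)}\cdots y_{n-1}^{(i_r)}$ with $r\ge0$, $1\le i_1,\dots,i_r<k$ and $i_1+\cdots+i_r\le k$. Splitting into families, we get
\[
y_n^{(k)}=\sum_{j=1}^n\Pi_{j,n}W_j^{(k)}.
\]
We claim that $\|y_n^{(k)}\|_{L^q}\le C_{k,q}m^{2k-1}$ for all $n$ and $q\ge1$. If this holds for the orders below $k$, then $\|W_j^{(k)}\|_{L^{2q}}\le Cm^{2k-2}$. Proposition \ref{prop:extinction} gives $\sum_j\|\Pi_{j,n}\|_{L^{2q}}\le Cm$, and the claim for $k$ follows by H\"older's inequality.

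Another use of the chain rule gives $|\partial_\beta^kEv(x_n)|\le C_km^{2k-1}$. By the Arzel\`a--Ascoli theorem $\Lambda$ is infinitely differentiable in $\beta$, and
\begin{equation}\label{eq:deriv}
|\partial_\beta^k\Lambda|\le C_k(1+\Gamma)^{4k-2},\qquad k\ge1.
\end{equation}
As $\Gamma\le C+2|\log\sin\theta|$, the right side has an integrable majorant on $(0,\pi)$. So \eqref{eq:F} can be differentiated under the integral any number of times.
\end{proof}

From now on we assume \eqref{eq:ass}. Fix $\beta_0>0$, write $\beta=\beta_0+w$, and let $[f]_k=f^{(k)}(0)/k!$ for a function $f$ of $w$. Near $\theta=0$ we take $\Gamma$ as the variable of integration, so that $S=(e^\Gamma-1)^{-1/2}$ and $\sin\theta=S/\sinh2\beta H$. Then $|d\theta|=\chi e^{-\Gamma/2}d\Gamma$, where
\[
\chi=\tfrac12(1-e^{-\Gamma})^{-3/2}(\sinh^22\beta H-S^2)^{-1/2}.
\]
For $\Gamma\ge\Gamma_0$ with $\Gamma_0$ large, $\chi$ and $b$ are holomorphic and uniformly bounded in a fixed disc around $w=0$, and $b=4\beta H+O(e^{-\Gamma})$ there. The proof of \eqref{eq:deriv} therefore applies also to derivatives at fixed $\Gamma$. By Proposition \ref{prop:analytic} the remaining values of $\theta$ contribute an analytic function. With $f_\Gamma(w)=\chi\Lambda$ we obtain
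\begin{equation}\label{eq:split}
\frac{F^{(k)}(\beta_0)}{k!}=\frac1{2\pi}\int_{\Gamma_0}^\infty[f_\Gamma]_k\,e^{-\Gamma/2}\,d\Gamma+O(C^k).
\end{equation}

We will approximate $f_\Gamma$ by functions that can be controlled for complex $w$. Fix $R>0$, and consider parameters
\[
\Omega\ge\Gamma\ge\Gamma_0,\qquad w\in\mathbb C,\quad|w|<R/\Omega.
\]
Unless stated otherwise, $o(1)$ refers to $\Gamma\to\infty$ and is uniform in $\Omega$ and $w$. The constants $C$ and $\Gamma_0$ may depend on $R$, and $\Gamma_0$ is increased when necessary.

Let $p$ be the density of $\xi=\xi(\beta_0)$. By \eqref{eq:ass} we can fix $\eta\in(0,1/7)$, as small as we wish, with $Ee^{2\eta|\xi|}<\infty$. Put $\|f\|_\eta=\int_\R|f(x)|e^{\eta|x|}dx$. We replace the law of the complex step $z=b+2\log\tanh\beta J$ by a kernel on the real line, using a de la Vall\'ee Poussin kernel with a Gaussian factor:
\[
V(\tau)=\frac{\cos\Omega\tau-\cos2\Omega\tau}{\pi\Omega\tau^2}\,e^{-\Omega\tau^2},\qquad
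\kappa(x)=EV(x-z),\qquad Kf(y)=\int_\R\kappa(x-y)f(x)\,dx.
\]

\begin{proposition}\label{prop:kernel}
The kernel $\kappa$ is holomorphic in $w$ for the norm $\|\cdot\|_\eta$, and the following hold.
\begin{enumerate}
\item[(i)] If $y\in\R$, and $f$ is holomorphic with $|f(y+x)|\le Be^{\eta|\Re x|}$ for $|\Im x|<1$, then $|Kf(y)-Ef(y+z)|\le CBe^{-\Omega/6}$.
\item[(ii)] We have $\|\kappa-p\|_\eta=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The function $V$ is entire. For real $\tau$ and complex $\tau'=O(1/\Omega)$,
\begin{equation}\label{eq:V}
|V(\tau+\tau')|+\Omega^{-1}|V'(\tau+\tau')|\le C\overline V(\tau),\qquad
\overline V(\tau)=\frac{\Omega e^{-\Omega\tau^2/2}}{1+\Omega^2\tau^2}.
\end{equation}
Since $J$ is a smooth function of $\xi\in(-\infty,4\beta_0H)$, we can write $z=\xi+d_0+w\Delta(\xi)$, where $d_0=O(e^{-\Gamma})$ is a real constant. Uniformly in the parameters, $\Delta$ is bounded, by \eqref{eq:tanh}, and Lipschitz on compact subsets of this interval. Holomorphy follows from \eqref{eq:V} by dominated convergence.

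(i) We may assume $|\Im z|\le1/2$. A shift of the contour gives $Kf(y)=E\int_\R V(\tau)f(y+z+\tau)\,d\tau$. Now $V(\tau)$ is the average over $\nu\in[\Omega,2\Omega]$ of
\[
\frac{e^{i\nu\tau}-e^{-i\nu\tau}}{2\pi i\tau}\,e^{-\Omega\tau^2}.
\]
Move the contour to $\Im\tau=-1/4$, and then move the term containing $e^{i\nu\tau}$ to $\Im\tau=1/4$. The residue at $0$ contributes $f(y+z)$. On the two lines the exponential factors have modulus at most $e^{-3\Omega/16-\Omega(\Re\tau)^2}$. The remainder is thus at most $CBe^{\eta|\Re z|}e^{-\Omega/6}$, and we take expectations.

(ii) By \eqref{eq:V}, the linear map sending $p$ to $\int p(x')V(\cdot-x'-d_0-w\Delta(x'))\,dx'$ is uniformly bounded for $\|\cdot\|_\eta$. It is therefore enough to treat a continuous function $p$ with compact support in $(-\infty,4\beta_0H)$. Extend $\Delta$ from this support to a bounded Lipschitz function on $\R$. Then
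\[
\kappa(x+d_0)=\int_\R p(x-\tau)V\big(\tau-w\Delta(x-\tau)\big)\,d\tau.
\]
Replacing $\Delta(x-\tau)$ by $\Delta(x)$ changes the integral by at most $C\int|\tau|\overline V(\tau)d\tau=o(1)$. Replacing $p(x-\tau)$ by $p(x)$ also changes it by $o(1)$, because $\overline V$ has bounded mass which concentrates at $0$. What remains is $p(x)\int V$, and $\int V=1+o(1)$ by (i). So $\kappa\to p$ uniformly. Outside a fixed compact set \eqref{eq:V} provides a Gaussian majorant, and (ii) follows.
\end{proof}

For $U\in L^\infty(0,\Gamma)$ define $PU=K(g'\cdot U\circ g)$ on $(0,\Gamma)$. This is the smoothed version of the operator whose $n$-th power is $E[\Pi_{0,n}U(y_n)\mid y_0=\cdot\,]$, so it describes the evolution of one family. We can recover $\Lambda$ from any solution of
\begin{equation}\label{eq:U}
U-PU=t\,Kv',\qquad t\in\mathbb C.
\end{equation}

\begin{proposition}\label{prop:poisson}
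Let $U$ and $t$ satisfy \eqref{eq:U} with $|t|\le C\Gamma$, and let $\Phi$ be a primitive of $U$ with $|\Phi|\le C\Gamma^2$. Then
\[
\ell=K(\Phi\circ g+tv)-\Phi
\]
is constant on $[0,\Gamma]$. If $w$ is real, then $|t\Lambda-\ell|\le Ce^{-\Omega/7}$.
\end{proposition}

\begin{proof}
The derivative of $\ell$ vanishes by \eqref{eq:U}. The identity $\Phi=K(\Phi\circ g+tv)-\ell$ extends $\Phi$ to an entire function. Let $B$ be the maximum of $|\Phi|$ on the rectangle $0\le\Re y\le\Gamma$, $|\Im y|\le1$.

Let $p^\circ$ be the convolution of $p$ with a fixed Gaussian density such that $\int|p-p^\circ|\le1/4$. Then $p^\circ$ is entire, and $\int|\kappa-p^\circ|\le1/2$ by Proposition \ref{prop:kernel}. On the rectangle we have
\[
\Phi(y)+\ell=\int_\R(\kappa-p^\circ)(x)\Phi(g(y+x))\,dx+\int_\R p^\circ(x-y)\Phi(g(x))\,dx+t\int_\R\kappa(x)v(y+x)\,dx,
\]
by analytic continuation from real $y$. By \eqref{eq:strip} the first term is at most $B/2$ in modulus. The second involves $\Phi$ only on $[0,\Gamma]$, and it is $O(\Gamma^2)$. So are the third term and $\ell$. Hence $B\le C\Gamma^2$.

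We can now apply Proposition \ref{prop:kernel}(i) to $\Phi\circ g+tv$ at each $y\in[0,\Gamma]$. For real $w$ it gives
\[
E\Phi(y_n)+tEv(x_n)=E\Phi(y_{n-1})+\ell+O(\Gamma^2e^{-\Omega/6}).
\]
Averaging over $n$ completes the proof.
\end{proof}

Approximation on the real axis at this rate is enough to compare Taylor coefficients.

\begin{proposition}\label{prop:transfer}
Let $r>0$ and $\Gamma\ge1$, and let $f$ be defined on $(-r/\Gamma,r/\Gamma)$ and analytic at $0$. Suppose that for every $\Omega\ge\Gamma$ there is a holomorphic function $\tilde f_\Omega$ on $|w|<r/\Omega$ with $|\tilde f_\Omega|\le B$, and with $|f-\tilde f_\Omega|\le Be^{-\Omega/7}$ for real $w$. Then
\[
\big|[f]_k-[\tilde f_\Omega]_k\big|\le B\,C_0^k\,k!\,e^{-c_0\Omega},\qquad k\ge1,
\]
where $C_0,c_0>0$ depend only on $r$.
\end{proposition}

\begin{proof}
On $|w|<r/(2\Omega)$ the function $\tilde f_{\Omega+1}-\tilde f_\Omega$ is bounded by $2B$, and on the real diameter by $2Be^{-\Omega/7}$. The two-constants theorem, applied in both half discs, bounds it by $2Be^{-2c_0\Omega}$ on $|w|\le r/(4\Omega)$, with an absolute constant $c_0>0$. Its $k$-th coefficient is thus at most
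\[
2Be^{-2c_0\Omega}(4\Omega/r)^k\le2B\big(4/(rc_0)\big)^kk!\,e^{-c_0\Omega}.
\]
Since $f$ is analytic at $0$, the same argument applied to $f-\tilde f_\Omega$ shows that $[\tilde f_\Omega]_k\to[f]_k$ as $\Omega\to\infty$. Now sum the bound over $\Omega,\Omega+1,\dots$
\end{proof}

In the next two propositions $\beta_0=\beta_c$, so that $E\xi=0$. The function $1-Ee^{s\xi}$ has a double zero at $s=0$ and positive real part on the rest of the imaginary axis. By the Riemann--Lebesgue lemma it tends to $1$ as $|\Im s|\to\infty$, uniformly in $|\Re s|\le\eta$. We take $\eta$ so small that it has no other zero in this strip.

Let $g_0(x)=\log(1+e^x)$. The two ends of $(0,\Gamma)$ are described by the operators
\[
P_0\varphi(y)=E\big[g_0'(y+\xi)\varphi(g_0(y+\xi))\big],\qquad
P_1\varphi(y)=E\big[g_0'(y-\xi)\varphi(g_0(y-\xi))\big],\qquad y>0.
\]
Let $\cB$ be the Banach space of functions on $(0,\infty)$ with $\|\varphi\|=\operatorname{ess\,sup}e^{\eta y}|\varphi(y)|<\infty$.

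\begin{proposition}\label{prop:half}
For $i=0,1$ the map $(a,\varphi)\mapsto(I-P_i)(a+\varphi)$ is an isomorphism of $\mathbb C\times\cB$ onto $\cB$.
\end{proposition}

\begin{proof}
We treat $i=0$; for $i=1$ replace $\xi$ by $-\xi$. As $g_0(x)\ge x$ and $0<g_0'\le1$, the norm of $P_0$ on $\cB$ is at most $\|p\|_\eta$. Also, $(I-P_0)1\in\cB$, because $0\le1-g_0'(x)\le e^{-\eta x}$. So the map is bounded.

Let $\xi_1,\xi_2,\dots$ be independent copies of $\xi$. Using $g_0'(x)=e^{x-g_0(x)}$ and $g_0>0$ as in \eqref{eq:block}, we get
\[
P_0^n1(y)\le E\min\Big\{1,\exp\Big(y+\min_{j\le n}(\xi_1+\cdots+\xi_j)\Big)\Big\}\to0,\qquad n\to\infty,
\]
since a centered nondegenerate random walk is unbounded below. Hence $I-P_0$ is injective on bounded functions.

Let $W\varphi(y)=\int_0^\infty p(y'-y)\varphi(y')\,dy'$. We use the theorem of \citet{krein62}: the identity minus a Wiener--Hopf operator with integrable kernel is Fredholm on $L^\infty(0,\infty)$ if its symbol does not vanish, and up to sign its index is the winding number of the symbol. After conjugation by $e^{\eta y}$, the symbol of $I-W$ is $1-Ee^{s\xi}$ on the line $\Re s=-\eta$. Deform this line into the imaginary axis, indented by a small half circle around $0$. The symbol has positive real part on the straight pieces, and is asymptotic to $-\sigma^2s^2/2$ on the half circle. It therefore winds once, and $I-W$ has index $\pm1$ on $\cB$.

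The operator $P_0$ has kernel $p(h_0(y')-y)$, where $h_0(y')=y'+\log(1-e^{-y'})$ is the inverse of $g_0$. If $p$ is replaced by a smooth function with compact support, the kernel of $P_0-W$ vanishes for $|y-y'|>C$, and it is $O(e^{-y})$ together with its $y$-derivative. Then $P_0-W$ is compact on $\cB$ by the Arzel\`a--Ascoli theorem. By approximation in $\|\cdot\|_\eta$ it is compact for our $p$ too.

So $I-P_0$ has index $\pm1$ on $\cB$, and injectivity forces the value $-1$. Adding the constants to the domain gives an injective map of index $0$, which is an isomorphism.
\end{proof}

Put $e_\alpha(x)=(e^{\alpha x}-1)/\alpha$, with $e_0(x)=x$, and $q_\alpha(x)=\int_0^xe_\alpha$. The function $Ee_\alpha(\xi(\beta_c+w))$ is holomorphic near $(\alpha,w)=(0,0)$, vanishes there, and has linear part $\sigma^2\alpha/2+\mu w$. So there is a holomorphic function $\alpha=\alpha(w)$, real for real $w$, with
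\begin{equation}\label{eq:alpha}
Ee_\alpha(\xi(\beta_c+w))=0,\qquad\alpha=-\varrho w+O(w^2).
\end{equation}
In our range of parameters $|\alpha|\Gamma\le C$ and $Ee_\alpha(z)=O(e^{-\Gamma})$.

\begin{proposition}\label{prop:glue}
There are real constants $a_0,a_1$, and for all $\Omega\ge\Gamma\ge\Gamma_0$ there are holomorphic functions $t$ and $\ell$ on $|w|<R/\Omega$, such that
\begin{equation}\label{eq:t}
t=e_\alpha(\Gamma)+a_0+a_1e^{\alpha\Gamma}+o(1),\qquad\ell=\sigma^2/2+o(1),
\end{equation}
and $|t\Lambda-\ell|\le Ce^{-\Omega/7}$ for real $w$.
\end{proposition}

\begin{proof}
We look for a solution of \eqref{eq:U} of the form
\[
U(y)=e_\alpha(y)+a+\varphi(y)+\psi(\Gamma-y),\qquad t=e_\alpha(\Gamma)+a-a',
\]
with $a,a'\in\mathbb C$ and $\varphi,\psi\in\cB$. Put $B=1+|a|+|a'|+\|\varphi\|+\|\psi\|$ and $\varpi(x)=e^{-\eta x}+e^{-\eta(\Gamma-x)}$. Let $r_i=(I-P_i)\mathrm{id}$, where $\mathrm{id}(y)=y$. These functions lie in $\cB$, since $E\xi=0$ and $|x-g_0'(x)g_0(x)|\le Ce^{-\eta x}$. Define $\mathcal E$ on $(0,\Gamma)$ by
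\begin{equation}\label{eq:err}
\begin{split}
(U-PU-tKv')(y)={}&\big[(I-P_0)(a+\varphi)+r_0\big](y)\\
&+\big[(I-P_1)(a'+\psi)-e^{\alpha\Gamma}r_1\big](\Gamma-y)+\mathcal E(y).
\end{split}
\end{equation}
It is affine in the unknowns and holomorphic in $w$. We claim that $|\mathcal E|\le o(1)B\varpi$.

First we show that $|(P-P_0)\varphi|\le o(1)\|\varphi\|\varpi$. Both $g'e^{-\eta g}$ and $g_0'e^{-\eta g_0}$ are at most $e^{-\eta x}$. By Proposition \ref{prop:kernel}(ii) we may thus replace $\kappa$ and $p$ by one smooth compactly supported function $p^*$, at the cost of an arbitrarily small multiple of $\|\varphi\|e^{-\eta y}$. For $y\ge2\Gamma/3$ both terms are at most $C\|\varphi\|e^{-\eta y}=o(1)\|\varphi\|\varpi(y)$. For $y<2\Gamma/3$ the two kernels are $p^*(h(y')-y)$ and $p^*(h_0(y')-y)$, where $h(y')=h_0(y')-\log(1-e^{y'-\Gamma})$ is the inverse of $g$. They vanish for $|y-y'|>C$ and differ by $O(e^{-\Gamma/3})$. This proves the bound. The term with $\psi$ is handled in the same way, by the symmetry in \eqref{eq:g}.

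It remains to treat $f=e_\alpha+a$. Since $g'-u'+v'=1$, we have $f-Pf-tKv'=(f-Kf)+KG$ with
\[
G=g'\cdot(f-f\circ g)-u'f+v'\cdot(f-t),\qquad f(x)-t=e^{\alpha\Gamma}e_\alpha(x-\Gamma)+a'.
\]
We have $Ef(y+z)-f(y)=e^{\alpha y}Ee_\alpha(z)$, so Proposition \ref{prop:kernel}(i) gives $|f-Kf|\le CB\Gamma e^{-\Gamma/6}\le o(1)B\varpi$ on $(0,\Gamma)$. Next let
\[
f_0(x)=x+a,\qquad f_1(x)=-e^{\alpha\Gamma}x+a',\qquad G_i=f_i-g_0'\cdot f_i\circ g_0,
\]
and let $\rho$ be the distance of $x\in\R$ from $\{0,\Gamma\}$. From the formulas, each of $G(x)$, $G_0(x)$ and $G_1(\Gamma-x)$ is bounded by $CB(1+\rho)e^{-\rho}$ on $[0,\Gamma]$, and by $CB(1+\rho)e^{|\alpha|\rho}$ outside. So each is at most $CB(1+\rho)e^{-\eta\rho/2}\varpi(x)$. Where $\rho$ stays bounded, $G(x)-G_0(x)-G_1(\Gamma-x)=o(1)B$, because $\alpha\to0$. Consequently,
\[
|G(x)-G_0(x)-G_1(\Gamma-x)|\le o(1)B\varpi(x),\qquad x\in\R.
\]
As $\varpi(y+x)\le\varpi(y)e^{\eta|x|}$, Proposition \ref{prop:kernel}(ii) yields
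\[
KG(y)=EG_0(y+\xi)+EG_1(\Gamma-y-\xi)+o(1)B\varpi(y).
\]
Since $E\xi=0$, the two expectations equal $(I-P_0)f_0(y)$ and $(I-P_1)f_1(\Gamma-y)$. The claim is proved.

By \eqref{eq:err}, equation \eqref{eq:U} holds if
\[
\begin{split}
(I-P_0)(a+\varphi)&=-r_0-\mathcal E\,\mathbf 1_{(0,\Gamma/2)},\\
(I-P_1)(a'+\psi)&=e^{\alpha\Gamma}r_1-\mathcal E(\Gamma-\cdot)\,\mathbf 1_{(0,\Gamma/2)}.
\end{split}
\]
The terms containing $\mathcal E$ have norm $o(1)B$ in $\cB$. By Proposition \ref{prop:half} and a Neumann series, this system has a solution which is uniformly bounded and holomorphic in $w$. Let $a_i\in\R$ be the constant component of the preimage of $-r_i$ under $I-P_i$. Then $a=a_0+o(1)$ and $a'=-a_1e^{\alpha\Gamma}+o(1)$, which gives the formula for $t$.

We define $\ell$ by Proposition \ref{prop:poisson}, with
\[
\Phi(y)=q_\alpha(y)+ay+\int_{\Gamma/2}^y\big(\varphi(x)+\psi(\Gamma-x)\big)\,dx,
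\]
and evaluate it at $y=\Gamma/2$. The function $\Phi(g(x))+tv(x)-q_\alpha(x)-ax$ is $o(1)$ for $|x-y|\le\Gamma/4$, and at most $C\Gamma^2e^{\eta|x-y|/2}$ elsewhere. Since $\|\kappa\|_\eta\le C$, it contributes $o(1)$ to $\ell$. Using Proposition \ref{prop:kernel}(i) and the identity $q_\alpha(y+z)=q_\alpha(y)+q_\alpha(z)+e_\alpha(y)e_\alpha(z)$, we find
\[
\ell=Eq_\alpha(z)+e_\alpha(y)Ee_\alpha(z)+aEz+o(1)=\sigma^2/2+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}]
Let $C_0,c_0$ be the constants of Proposition \ref{prop:transfer} for $r=1/\varrho$. Choose $L\ge1$ with $C_0e^{-c_0L}\le\varrho/(2\pi)$, and then put $R=8\pi L/\varrho$. With $t$ and $\ell$ from Proposition \ref{prop:glue}, let $f_{\Gamma,\Omega}=\chi\ell/t$. In the variable $\zeta=\varrho\Gamma w$, formulas \eqref{eq:alpha} and \eqref{eq:t} give
\begin{equation}\label{eq:limit}
t/\Gamma=(1-e^{-\zeta})/\zeta+o(1).
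\end{equation}
In particular, $|t|\ge\Gamma/C$ where $|\zeta|\le3\pi/2$. The function $f_\Gamma$ is analytic at $0$ by Proposition \ref{prop:analytic}. So Proposition \ref{prop:transfer} applies with $B=C$, and for the choice $\Omega=\max(\Gamma,Lk)$ it gives
\[
\big|[f_\Gamma]_k-[f_{\Gamma,\Omega}]_k\big|\le Ck!\,(\varrho/2\pi)^k.
\]
The contribution of this error to \eqref{eq:split} is negligible compared with $(k-1)!(\varrho/\pi)^k$.

If $\Gamma_0\le\Gamma\le k/2$, then $|\zeta|\le3\pi/2$ on the disc $|w|\le3\pi/(\varrho k)$. Cauchy's estimate gives
\[
|[f_{\Gamma,\Omega}]_k|\le C(\varrho k/3\pi)^k\le C(e/3)^k\,k!\,(\varrho/\pi)^k,
\]
which is negligible too.

Now let $\Gamma>k/2$ and $k\to\infty$. Then $f_{\Gamma,\Omega}$ is meromorphic on $|\zeta|<4\pi$. By \eqref{eq:limit} and Rouch\'e's theorem, $t$ has exactly two zeros $w_\pm$ in $|\zeta|\le3\pi$. They are simple, with
\[
\varrho\Gamma w_\pm=\pm2\pi i+o(1),\qquad t'(w_\pm)=(1+o(1))\,\Gamma/w_\pm.
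\]
At these points \eqref{eq:t} reads $e^{\alpha\Gamma}-1=-\alpha(a_0+a_1+o(1))$, so that $\alpha\cdot(\Gamma+a_0+a_1+o(1))=\mp2\pi i$. By \eqref{eq:alpha}, the function $1/w+\varrho/\alpha(w)$ has a real limit at $0$. Hence there are complex conjugate constants $d_\pm$ such that
\[
\frac1{w_\pm}=\mp\frac{i\varrho}{2\pi}\big(\Gamma+d_\pm+o(1)\big).
\]
We apply the residue theorem on the circle $|\zeta|=3\pi$, where $|f_{\Gamma,\Omega}|\le C/\Gamma$. Since $\chi\to1/(2\sinh2\beta_cH)$ and $k/\Gamma\le2$, we get, uniformly in $\Gamma>k/2$,
\[
\begin{split}
[f_{\Gamma,\Omega}]_k&=-\sum_\pm\frac{\chi\ell}{t'}(w_\pm)\,w_\pm^{-k-1}+O\Big(\frac1\Gamma\Big(\frac{\varrho\Gamma}{3\pi}\Big)^k\Big)\\
&=-\frac{\sigma^2}{2\Gamma\sinh2\beta_cH}\Big(\frac{\varrho\Gamma}{2\pi}\Big)^k\Big(\Re\big[(-i)^ke^{d_+k/\Gamma}\big]+o(1)\Big).
\end{split}
\]
The measure $\Gamma^{k-1}e^{-\Gamma/2}d\Gamma$ on $(0,\infty)$ has mass $2^k(k-1)!$, and after normalization $\Gamma/k\to2$ in probability. So \eqref{eq:split} gives
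\[
\frac{F^{(k)}(\beta_c)}{k!}=-\frac{\sigma^2}{4\pi\sinh2\beta_cH}\,(k-1)!\,\Big(\frac\varrho\pi\Big)^k\Big(\Re\big[(-i)^ke^{d_+/2}\big]+o(1)\Big).
\]
As $e^{d_+/2}\ne0$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:off}]
Let $\beta_0\ne\beta_c$ and $R,L\ge1$. Now $E\xi\ne0$, so for small $\eta$ we have $Ee^{\pm\eta\xi}<1$, with the sign opposite to that of $E\xi$. By \eqref{eq:g} we have $g'e^{\pm\eta g}\le e^{\pm\eta x}$. Proposition \ref{prop:kernel}(ii) then provides $\lambda<1$ such that, for $\Gamma\ge\Gamma_0$,
\[
|U(y)|\le e^{\pm\eta y}\text{ on }(0,\Gamma)\qquad\text{implies}\qquad|PU(y)|\le\lambda e^{\pm\eta y}\text{ on }(0,\Gamma).
\]
That is, a power of the population size $e^y$ is a Lyapunov function. Put
\[
U=\sum_{n\ge0}P^nKv'\quad\text{if }E\xi<0,\qquad
U=1+\sum_{n\ge0}P^n(Ku'+K1-1)\quad\text{if }E\xi>0.
\]
We have $v'(x)\le e^{\eta(x-\Gamma)}$, $|u'(x)|\le e^{-\eta x}$ and $|K1-1|\le Ce^{-\eta\Gamma}$. So in both cases the series converges, $U$ is holomorphic in $w$, and $|U|\le C$. Since $g'=1+u'-v'$, equation \eqref{eq:U} holds with $t=1$.

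Proposition \ref{prop:poisson}, with $\Phi(0)=0$, gives a holomorphic function $\ell$ on $|w|<R/\Omega$ such that $|\ell|\le C\Gamma$, and $|\Lambda-\ell|\le Ce^{-\Omega/7}$ for real $w$. Apply Proposition \ref{prop:transfer} to $\chi\ell$ with $r=1$, and take $\Omega=\max(\Gamma,Lk)$. Together with Cauchy's estimate this gives
\[
|[f_\Gamma]_k|\le C\Gamma\Big(\frac{\Gamma^k+(Lk)^k}{R^k}+C_0^k\,k!\,e^{-c_0Lk}\Big).
\]
Inserting this in \eqref{eq:split}, we obtain
\[
\limsup_{k\to\infty}\bigg(\frac{|F^{(k)}(\beta_0)|}{k!^2}\bigg)^{1/k}\le\max\Big\{\frac{eL}R,\ C_0e^{-c_0L}\Big\}.
\]
The constants $C_0$ and $c_0$ do not depend on $R$ or $L$. Letting $R\to\infty$ and then $L\to\infty$ proves the theorem.
\end{proof}

\begin{thebibliography}{}

\bibitem[Collin et al.(2025)]{collin25}
Collin, O., Giacomin, G., Greenblatt, R.L. and Hu, Y. (2025)
On the Lyapunov exponent for the random field Ising transfer matrix, in the critical case.
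arXiv preprint.

\bibitem[Comets et al.(2019)]{comets19}
Comets, F., Giacomin, G. and Greenblatt, R.L. (2019)
Continuum limit of random matrix products in statistical mechanics of disordered systems.
\textit{Comm. Math. Phys.} \textbf{369} 171--219.

\bibitem[Derrida and Hilhorst(1983)]{derrida83}
Derrida, B. and Hilhorst, H.J. (1983)
Singular behaviour of certain infinite products of random $2\times2$ matrices.
\textit{J. Phys. A} \textbf{16} 2641--2654.

\bibitem[Fisher(1995)]{fisher95}
Fisher, D.S. (1995)
Critical behavior of random transverse-field Ising spin chains.
\textit{Phys. Rev. B} \textbf{51} 6411--6461.

\bibitem[Genovese et al.(2017)]{genovese17}
Genovese, G., Giacomin, G. and Greenblatt, R.L. (2017)
Singular behavior of the leading Lyapunov exponent of a product of random $2\times2$ matrices.
\textit{Comm. Math. Phys.} \textbf{351} 923--958.

\bibitem[Giacomin and Greenblatt(2022)]{giacomin22}
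Giacomin, G. and Greenblatt, R.L. (2022)
Lyapunov exponent for products of random Ising transfer matrices: the balanced disorder case.
\textit{ALEA Lat. Am. J. Probab. Math. Stat.} \textbf{19} 701--728.

\bibitem[Krein(1962)]{krein62}
Krein, M.G. (1962)
Integral equations on a half-line with kernel depending upon the difference of the arguments.
\textit{Amer. Math. Soc. Transl. (2)} \textbf{22} 163--288.

\bibitem[McCoy and Wu(1968)]{mccoy68}
McCoy, B.M. and Wu, T.T. (1968)
Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics.
\textit{Phys. Rev.} \textbf{176} 631--643.

\bibitem[Mode(1971)]{mode71}
Mode, C.J. (1971)
Multitype branching processes: theory and applications.
American Elsevier, New York.

\bibitem[Onsager(1944)]{onsager44}
Onsager, L. (1944)
Crystal statistics. I. A two-dimensional model with an order-disorder transition.
\textit{Phys. Rev.} \textbf{65} 117--149.

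\bibitem[Rogozin(1961)]{rogozin61}
Rogozin, B.A. (1961)
An estimate for concentration functions.
\textit{Theory Probab. Appl.} \textbf{6} 94--97.

\bibitem[Ruelle(1979)]{ruelle79}
Ruelle, D. (1979)
Analyticity properties of the characteristic exponents of random matrix products.
\textit{Adv. Math.} \textbf{32} 68--80.

\bibitem[Schultz et al.(1964)]{schultz64}
Schultz, T.D., Mattis, D.C. and Lieb, E.H. (1964)
Two-dimensional Ising model as a soluble problem of many fermions.
\textit{Rev. Mod. Phys.} \textbf{36} 856--871.

\bibitem[Shankar and Murthy(1987)]{shankar87}
Shankar, R. and Murthy, G. (1987)
Nearest-neighbor frustrated random-bond model in $d=2$: some exact results.
\textit{Phys. Rev. B} \textbf{36} 536--545.

\bibitem[Sz\H ucs(2014)]{szucs14}
Sz\H ucs, G. (2014)
Ergodic properties of subcritical multitype Galton--Watson processes.
arXiv preprint.

\end{thebibliography}
\end{document}
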